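\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\Ex}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Pa}{\mathcal P}
\newcommand{\Rec}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mob}{\operatorname{mob}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Divergence and Borel-type bounds for the $1/n$ expansions of
percolation critical values on the $n$-cube and $\Z^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van der Hofstad and Slade showed that the critical values of bond
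percolation on $\Z^n$ and on the $n$-cube have asymptotic expansions in
$1/n$, and conjectured that these diverge. We prove the conjecture for
both graphs. We also bound the error after $M$ terms by
$C^MM!\,n^{-M-1}$, uniformly in $M$ and $n$, and show that the factorial
is optimal. The expansion for the $n$-cube is not Borel summable.
\end{abstract}

\section{Main results}

Let $\G$ be $\Z^n$ or the $n$-cube $\Q_n=\{0,1\}^n$, and let each
nearest-neighbour bond be occupied independently with probability $p$.
The degree of $\G$ is $\Omega=\nu n$, where $\nu=2$ for $\Z^n$ and $\nu=1$
for $\Q_n$. Write $\chi(p)$ for the mean size of the cluster of $0$. On
$\Z^n$ the critical value is $p_c=\sup\{p:\chi(p)<\infty\}$. On $\Q_n$ we
follow \cite{BCHSS3} and define it by $\chi(p_c)=\lambda_02^{n/3}$, with
$\lambda_0$ a small constant.

Van der Hofstad and Slade \cite{HS05} proved that there are rationals
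$a_i=a_i(\G)$ with
\begin{equation}\label{e:HS}
 p_c=\sum_{i=1}^M a_i\Omega^{-i}+O_M(\Omega^{-M-1})
 \qquad\text{for each fixed $M$.}
\end{equation}
For both graphs $a_1=a_2=1$ and $a_3=\frac72$ \cite{HS95,HS06}. The
dependence of the error on $M$ was left open in \cite{HS05}, and it was
conjectured there that both series diverge. Our first theorem makes
\eqref{e:HS} uniform in $M$.

\begin{theorem}\label{t:upper}
For $\G=\Z^n$ and $\G=\Q_n$ there are constants $C,n_0$ such that, for all
$M\ge1$ and $n\ge n_0$,
\begin{equation}\label{e:upper}
 |a_M|\le C^MM!,\qquad
 \Big|p_c-\sum_{i=1}^Ma_i\Omega^{-i}\Big|\le C^MM!\,\Omega^{-M-1}.
\end{equation}
\end{theorem}

In particular, about $cn$ terms determine $p_c$ to within $e^{-c'n}$.

The second theorem proves the conjecture. The Borel transform of a formal
series $f=\sum f_is^i$ is $\B f(t)=\sum f_it^i/i!$. The expansion of
$\Omega p_c$ in $s=1/n$ is
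\[
 z(s)=\sum_{i\ge0}a_{i+1}\nu^{-i}s^i ,
\]
and $\B z$ converges near $0$ by Theorem~\ref{t:upper}. For $\Q_n$, put
$\psi_0(\mu)=e^{-\mu}\cosh\mu$ and $t_*=\log2$. For $\Z^n$, put
$\psi_0(\mu)=e^{-\mu}I_0(\mu)$, with $I_k$ the modified Bessel functions.
Let $\mu_*\approx1.280+2.980i$ be the zero of $I_0-I_1$ located in
Section~\ref{s:bessel}, and put
$t_*=-\log\psi_0(\mu_*)\approx1.524+0.549i$. In both cases, $\Rec$ is the
closed axis-parallel rectangle with opposite corners $0$ and $t_*$. For
$\Q_n$ it is the segment $[0,\log2]$.

\begin{theorem}\label{t:lower}
For $\G=\Z^n$ and $\G=\Q_n$, the function $\B z$ has no holomorphic
extension to a neighbourhood of $\Rec$. Consequently
\begin{equation}\label{e:lower}
 \limsup_{i\to\infty}\Big(\frac{|a_i|}{i!}\Big)^{1/i}\ge\frac{\nu}{|t_*|}
 >\begin{cases}1.23&(\G=\Z^n)\\ 1.44&(\G=\Q_n).\end{cases}
\end{equation}
Both series $\sum a_i\Omega^{-i}$ diverge for every $n$, and the series
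for $\Q_n$ is not Borel summable.
\end{theorem}

Thus Theorem~\ref{t:upper} is optimal apart from the value of $C$. We do
not prove that the first inequality in \eqref{e:lower} is an equality, and
we do not decide whether the series for $\Z^n$ is Borel summable.

\medskip\noindent{\bf Remark.}
On $\Q_n$, if $2^{-n/3}\ll\epsilon\ll1$, then
\begin{equation}\label{e:window}
 \chi(p_c-\epsilon/n)\sim1/\epsilon,\qquad
 \chi(p_c+\epsilon/n)\sim4\epsilon^22^n,
\end{equation}
by \cite[Theorem~1.1]{BCHSS3} and \cite[Theorem~1.1]{HN}. So for fixed
$\alpha>0$, every $p$ with $e^{\alpha n}\le\chi(p)\le e^{-\alpha n}2^n$ is
exponentially close to $p_c$. Since $e^{-cn}\le M!(cn)^{-M}$, every such
$p$ satisfies \eqref{e:upper}, with constants depending on $\alpha$.

\medskip
Expansions of $p_c(\Z^n)$ go back to Gaunt and Ruskin \cite{GR}; see
\cite{MM} for more recent computations. The closest predecessor of
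Theorem~\ref{t:upper} is due to Graham \cite{Gra}, who proved the
analogous bounds for the self-avoiding walk, building on \cite{HS95}. His
proof uses finite-memory walks, and does not give divergence. From
\cite{HS95,Gra,HS05} we take the idea of counting configurations by the
number of coordinate directions they use. The closest predecessor of
Theorem~\ref{t:lower} is the divergence found by Gerber and Fisher
\cite{GF} for the exactly solvable spherical model, where the Borel
transform is essentially the inverse function of $-\log\psi_0$.

We show that the same inverse function produces a singularity for
percolation. It enters through one diagram, a cycle through $0$ and $x$,
and the work lies in proving that the other diagrams cannot cancel it. Our
diagrammatic expansion is a version of the classical linked cluster
expansion \cite{Wor}, written with Schwinger parameters.

Throughout, $C$ and $c$ are positive constants which may change from line
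to line. They never depend on $n$, on the order of expansion, or on the
diagram under consideration.

\section{Application of the lace expansion}

Set $\bar p_c=p_c$ for $\Z^n$, and define $\bar p_c$ by
$\chi(\bar p_c)=2^{n/10}$ for $\Q_n$. Then $\Omega\bar p_c\to1$, and
$|p_c-\bar p_c|\le C2^{-n/10}/n$ by \eqref{e:window}. For large $n$ and
$p<\bar p_c$, the lace expansion \cite{HS90,BCHSS2} gives
\begin{equation}\label{e:lace}
 \chi(p)=\frac{1+\hat\Pi_p}{1-\Omega p(1+\hat\Pi_p)},
 \quad\text{that is,}\quad
 1-\Omega p(1+\hat\Pi_p)=\frac1{1+\Omega p\chi(p)} .
\end{equation}
We recall the formula for $\hat\Pi_p$ in Section~\ref{s:trunc}. For every
$n$, \eqref{e:lace} determines a Taylor series
$\hat\Pi_p=\sum_b\sigma_b(n)p^b$ at $p=0$.

\begin{prop}\label{p:coeff}
We have $\sigma_0=\sigma_1=0$. For $b\ge2$,
$\sigma_b(n)=\sum_{0\le j\le b/2}\sigma_{b,j}n^j$ with
$|\sigma_{b,j}|\le C^bb^{b-j}$.
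\end{prop}

\begin{prop}\label{p:trunc}
For large $n$, $1\le K\le n/2$ and $p<\bar p_c$,
\[
 \Big|\hat\Pi_p-\sum_{b<K}\sigma_b(n)p^b\Big|
 \le(C\Omega p)^K(K/n)^{K/2}.
\]
\end{prop}

Substituting $p=Z/\Omega$ and $n=1/s$ gives the formal series
$\hat\Pi(Z,s)=\sum_{b,j}\sigma_{b,j}\nu^{-b}Z^bs^{b-j}$.

\begin{prop}\label{p:sing}
If $\B z$ extends holomorphically to a neighbourhood of $\Rec$, then the
Borel transform of $\hat\Pi(z(s),s)$ does not.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:upper} assuming
Propositions~\ref{p:coeff} and \ref{p:trunc}]
Let $P_M(Z,s)$ consist of the terms of $\hat\Pi(Z,s)$ with $b<2M$. For a
small constant $c$ we have $|P_M|\le1/100$ when $|Z|\le2$ and
$|s|\le c/M$. By Rouch\'e's theorem, $Z(1+P_M)=1$ has a unique root
$Z_M(s)$ in $|Z-1|<\frac12$, holomorphic in $s$. The omitted terms are
$O(s^M)$, so $Z_M$ agrees modulo $s^M$ with the unique formal solution
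$\sum z_is^i$ of $Z(1+\hat\Pi(Z,s))=1$. Cauchy's estimate gives
$|z_i|\le2((i+1)/c)^i$ and
\[
 \Big|Z_M(s)-\sum_{i<M}z_is^i\Big|\le4(M|s|/c)^M\qquad(|s|\le c/2M).
\]

Suppose $n\ge2M/c$. Apply Proposition~\ref{p:trunc} with $K=2M$, and let
$p\uparrow\bar p_c$ in \eqref{e:lace}. Then $Z=\Omega\bar p_c$ solves
$Z(1+P_M(Z,1/n))=1$ up to an error $(CM/n)^M+C2^{-n/10}$. Since
$|\partial_Z(ZP_M)|\le\frac12$ for $|Z-1|\le\frac12$, it follows that
\[
 \Big|\Omega p_c-\sum_{i<M}z_in^{-i}\Big|\le(CM/n)^M .
\]
Comparison with \eqref{e:HS} shows that $\sum z_is^i=z(s)$, and
\eqref{e:upper} follows. If $n<2M/c$, then $p_c$ and each of the $M$ terms
of the sum in \eqref{e:upper} are at most $(CM/n)^{M+1}$, which suffices.
\end{proof}

We need some standard facts about Borel transforms. We have
$\B(fg)=\B f\star\B g$, where
\begin{equation}\label{e:star}
 (F\star G)(t)=F(0)G(t)+\int_0^tF'(t-t')G(t')\,dt' .
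\end{equation}
Let $W\ni0$ be bounded, open and convex, and let $\B f$ be holomorphic
near $\overline W$. If $f_0=0$, induction gives
\begin{equation}\label{e:power}
 |\B(f^q)(t)|\le(C|t|)^q/q!\qquad(t\in W).
\end{equation}
For general $f_0$, the binomial theorem then gives $|\B(f^q)|\le C^q$.
Hence the series whose transforms extend to a neighbourhood of $\Rec$ form
an algebra. When $f_0=0$, we remain in this algebra if we divide $f$ by
$s$, or substitute $f$ into a convergent power series.

\begin{proof}[Proof of Theorem~\ref{t:lower} assuming
Propositions~\ref{p:coeff}--\ref{p:sing}]
The previous proof showed that $\hat\Pi(z(s),s)=1/z(s)-1$. If $z$ belonged
to the above algebra, then so would $1/z-1$, contrary to
Proposition~\ref{p:sing}. As $\Rec\subset\{|t|\le|t_*|\}$, the radius of
convergence of $\B z$ is at most $|t_*|$, which is \eqref{e:lower}. For
$\Q_n$, Borel summability would require an extension along the positive
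axis.
\end{proof}

We prove Proposition~\ref{p:coeff} in Section~\ref{s:Pi} and
Proposition~\ref{p:sing} in Section~\ref{s:borel}, except for one lemma.
That lemma and Proposition~\ref{p:trunc} are proved in
Section~\ref{s:error}.

\section{The Taylor series of $\hat\Pi_p$}\label{s:Pi}

\subsection{Diagrams}

A \emph{network} is a finite connected simple graph $H$ with terminals
$o,x$, in which every edge lies on a self-avoiding path from $o$ to $x$.
The trivial network, a single vertex, is allowed. Let $b$ be the number of
edges, $L_H$ the cycle rank, and
\[
 \gamma(H)=\sum_{H'}(-1)^{b-|H'|}I[H'\text{ connects $o$ to $x$}],
\]
where $H'$ runs over sets of edges of $H$. This number is unchanged by
subdividing an edge, and is multiplicative when networks are joined in
series. By inclusion-exclusion, the Taylor series of $\chi$ is the sum of
$\gamma(H)p^b/|\Aut H|$ over isomorphism classes of networks and injective
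homomorphisms $H\to\G$. Homomorphisms always send $o$ to $0$, and
automorphisms fix both terminals.

A \emph{diagram} is a network together with a partition $\pi$ of its
vertices into independent sets, called \emph{blocks}. Merging each block
to a point gives a multigraph $\Gamma=H/\pi$. Let $L$ be its cycle rank
and $\hom(\Gamma)$ the number of its homomorphisms to $\G$. Put
\[
 \mob(\pi)=\prod_{B\in\pi}(-1)^{|B|-1}(|B|-1)!,\qquad
 w=\frac{\gamma(H)\mob(\pi)}{|\Aut(H,\pi)|}.
\]
M\"obius inversion gives $\chi=\sum w\hom(\Gamma)p^b$, summed over
isomorphism classes of diagrams.

A \emph{branch vertex} of $H$ is a vertex of degree at least $3$, or a
terminal of degree at least $2$. There are at most $2L_H$ of them. Any
other vertex is \emph{marked} if its block is not a singleton. A vertex is
\emph{plain} if it is not a terminal, not a branch vertex and not marked.
A \emph{line} is a maximal path whose interior vertices are plain. If
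there are $E$ lines, then there are $b-E$ plain vertices. The
\emph{complexity} of the diagram is
\[
 m=L_H+\#\{\text{marked vertices}\}.
\]
The number of non-plain vertices is $E+1-L_H$, so $m\le E+1$ and
$E\le3m+1$.

Let $\mathcal X(p,y,\zeta)=\sum w\hom(\Gamma)p^by^{b-E}\zeta^m$, and let
$\Sigma(p,y,\zeta)$ be the same sum over the nontrivial diagrams for which
$\Gamma$ has no bridge. A bridge of $\Gamma$ is a bridge of $H$, so it
separates $o$ from $x$. Cutting all bridges therefore gives a sequence of
trivial or bridgeless diagrams. Under this operation $w$ is multiplicative
and $m$ is additive. Each bridge contributes a factor $\Omega p$, and a
trivial piece between two bridges is a plain vertex. Thus
\begin{equation}\label{e:chain}
 \mathcal X=1+\Sigma+\frac{\Omega p(1+\Sigma)^2}{1-\Omega p(y+\Sigma)} .
\end{equation}
Comparing with \eqref{e:lace}, we get $\hat\Pi_p=\Sigma(p,1,1)$.

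Next we sum out immediate reversals. A \emph{spike} is a block consisting
of two non-terminal vertices of degree $2$ which have a common plain
neighbour. To insert a spike, we replace a plain vertex by a path on three
vertices and make its two ends a block. This multiplies
$w\hom(\Gamma)p^b\zeta^m$ by $-\zeta^2\Omega p^2$, and preserves the
number of plain vertices. Call a nontrivial bridgeless diagram
\emph{reduced} if it has no spike. Every nontrivial bridgeless diagram
arises from a unique reduced one by inserting a nested sequence of spikes,
possibly empty, at each plain vertex. Hence $\Sigma(p,y,\zeta)$ is the sum
over reduced diagrams with $y$ replaced by $y/(1+\zeta^2\Omega p^2)$.
Taking $y=y_\zeta=(1+\zeta^2\Omega p^2)/(1+\Omega p^2)$, we obtain
\begin{equation}\label{e:Sigmam}
 \Sigma(p,y_\zeta,\zeta)=\sum_{m\ge1}\Sigma_m\zeta^m,\qquad
 \Sigma_m=\sum_{\substack{\text{reduced diagrams}\\
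 \text{of complexity }m}}
 \frac{w\hom(\Gamma)p^b}{(1+\Omega p^2)^{b-E}} .
\end{equation}
In particular $\hat\Pi_p=\sum_m\Sigma_m$.

\subsection{Diagrams of high complexity}

We will repeatedly pass from bounds in integer dimensions to bounds on
coefficients, as follows.

\begin{lemma}\label{l:interp}
If $P(n)=\sum_{j\le d}P_jn^j$ and $N\ge d+1$ is an integer, then
$\sum_j|P_j|N^j\le C^d\max_{n=1,\dots,N}|P(n)|$.
\end{lemma}

\begin{proof}
Interpolate at $h,2h,\dots,(d+1)h$, where $h=\lfloor N/(d+1)\rfloor$. In
the norm on the left, the Lagrange basis polynomials have total norm at
most $\sum_i(2N/h)^d/(i!(d-i)!)=(4N/h)^d/d!\le C^d$.
\end{proof}

\begin{lemma}\label{l:complex}
We have $\Sigma_m=\sum_{b\ge2\vee(m/2)}\sum_{j\le b/2}\sigma_{b,j,m}n^jp^b$
with $|\sigma_{b,j,m}|\le C^bb^{b-j-m/6}$.
\end{lemma}

Summing over $m\le2b$ proves Proposition~\ref{p:coeff}.

\begin{proof}
A homomorphism of a bridgeless graph cannot use a coordinate direction
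exactly once. Sorting by the set of directions used, we see that
$\hom(\Gamma)$ is a polynomial in $n$ of degree at most $b/2$. This gives
the form of $\Sigma_m$.

We claim that for $b,\Omega\le N$, each coefficient of $p^by^i\zeta^m$ in
$\mathcal X$ has modulus at most $C^bN^{b-m/6}$. Fix $H$, a homomorphism
$\phi$ of $H$, and the set $A$ of marked vertices. This fixes $i$ and $m$.
Now sum $\mob(\pi)$ over the partitions with marked set $A$ on whose
blocks $\phi$ is constant. The sum factorises over sites of $\G$. Since
the sum of $\mob$ over all partitions of a $k$-set is $I[k\le1]$, a site
receiving $k_0$ branch vertices and $k$ vertices of $A$ contributes
\[
 \sum_{j=0}^k(-1)^{k-j}\binom kjI[k_0+j\le1].
\]
This has modulus at most $2^k$. It vanishes if $k_0\ge2$ or if
$(k_0,k)=(0,1)$. So it suffices to count pairs $(H,\phi)$ in which $\phi$
is injective on branch vertices, and at least $|A|$ vertices share their
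site with another vertex.

Explore $H$ depth first from $o$. This gives a plane tree with $b$
\emph{steps}, of which $L_H$ are \emph{closing}: they return to an earlier
vertex, necessarily a branch vertex, and are recorded as leaves. A branch
vertex is determined by its site. Thus $(H,\phi)$ is determined by the
tree, boundedly many labels per step, and the directions of the steps. The
tree and labels have $C^b$ possibilities.

A step other than the first is a \emph{restart} if it does not leave the
vertex discovered by the previous step. There are at most $L_H$ restarts,
and each leaves a branch vertex. Suppose that $L_1$ closing steps are
restarts. They form a set of bonds among at most $2L_H$ sites. Two sites
have at most two common neighbours, so $k$ sites span at most $k^{3/2}$
bonds. Given the other steps, these $L_1$ steps can therefore be chosen in
at most $C^bN^{L_1/2}$ ways.

At least $L_H+|A|/2$ steps end at a site already visited. At least
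$k_1=(L_H-L_1)\vee(|A|/2)$ of them are not restarts. Such a step and its
predecessor form a two-step walk from a known site to one of at most $b$
known sites, so the pair has at most $\Omega+2b\le3N$ possibilities. We
can select $k_1/2$ disjoint pairs. The total count is at most
$C^bN^{b-(L_1+k_1)/2}$, and $L_1+k_1\ge L_H\vee(|A|/2)\ge m/3$. This
proves the claim.

Now fix $n$ with $\Omega\le N$. Work modulo $p^{N+1}$, with the
submultiplicative norm
$\|\sum f_{b,m}p^b\zeta^m\|=\sum|f_{b,m}|(c/N)^bN^{m/6}$. For small $c$ we
have $\|y_\zeta\|\le2$, $\|\Omega p\|\le c$ and
$\|\mathcal X(p,y_\zeta,\zeta)-1\|\le Cc$. Regard \eqref{e:chain} as a
fixed point equation for $\Sigma$. It has a unique formal solution, and it
is a contraction on the unit ball. So $\|\Sigma(p,y_\zeta,\zeta)\|\le1$.
With $N=2b$, this bounds the coefficient of $p^b$ in $\Sigma_m$ by
$C^bb^{b-m/6}$ for all $n\le b$. Lemma~\ref{l:interp} completes the proof.
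\end{proof}

\subsection{Skeletons}\label{s:skel}

A line $e$ has \emph{type} $d_e=\min(3,\text{its length})$, and is
\emph{long} if $d_e=3$. The \emph{skeleton} of a reduced diagram is
obtained by forgetting the lengths of the long lines. Any lengths at least
$3$ give a reduced diagram again, with the same $\gamma,\mob,m,E,L$. From
now on $w$ is defined using the automorphism group of the skeleton, so
that we sum freely over these lengths. We regard the lines as the edges of
$\Gamma$.

The skeletons with given $E$ and $L$ satisfy
\begin{equation}\label{e:count}
 \sum|w|\le C^EE^L .
\end{equation}
Indeed, suppose that there are $V\le E+1$ non-plain vertices, in $V'$
blocks. Choosing a spanning tree and then the other $L_H$ lines gives at
most $C^EV^{L_H}$ graphs with terminals and types. We have
$|\gamma|\le2^E$, and $\sum_\pi|\mob(\pi)|$ is a Stirling number of the
first kind, at most $2^VV^{V-V'}$. Finally, $L=L_H+V-V'$. Note also that
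every vertex of $\Gamma$ not containing a terminal has degree at least
$3$, so that $E\le3L-1$.

Two lines are \emph{in series} if they are equal or form a cut of
$\Gamma$. This is an equivalence relation. Deleting a series class $S$ of
$k$ lines leaves $k$ bridgeless components, arranged in a ring. We call
them \emph{beads}. Their cycle ranks $L_1,\dots,L_k$ sum to $L-1$. A bead
is \emph{free} if it contains no terminal.

A free bead has $L_i\ge1$. If $L_i=1$ it is a cycle, and this cycle has
length at least $3$. To see this, suppose it is a double edge. If the ring
enters and leaves at different vertices, both have degree $3$ and are
singletons, so $H$ is not simple. If it enters and leaves at the same
vertex, that vertex is a spike.

Put $g_i=L_i\vee2$ for free beads and $g_i=L_i$ for the others. When $S$
contains $k'\ge1$ long lines, define
\[
 g=\sum_ig_i,\qquad r=g+2-k'\ge2+\sum_i(g_i-1).
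\]
At most two beads are not free, and $g_i-1\ge g_i/2$ for free beads. So
$r\ge g/2\ge(L-1)/2$, and hence $E\le6r+2$. Moreover, $r=0$ occurs only
for the \emph{main skeleton}, which consists of two long lines from $o$ to
$x$ and has $w=-\frac12$. Define $r_*=0$ for the main skeleton and
$r_*=1\vee(E/8)$ for all others. We have shown that
\begin{equation}\label{e:r}
 g\ge L-1,\qquad r\ge r_* .
\end{equation}

\section{The Borel transform}\label{s:borel}

\subsection{Integral representation}

Fix a skeleton with $\ell$ long lines, and put $d=\sum_ed_e\le3E$. Give
each long line length $3+i_e$, and put $J=\ell+\sum i_e$. For $q\ge0$,
define the formal series in $s=1/n$
\begin{equation}\label{e:Aq}
 A_q=\sum_{(i_e)}s^q\,J(J+1)\cdots(J+q-1)\,\Omega^{-b}\hom(\Gamma).
\end{equation}
The summand is $O(s^{b/2})$, so this is well defined.

Let $D$ be the step distribution of simple random walk on $\G$. Take
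variables $u_e$ for the long lines, set $u_e=0$ for the others, and write
$U=\sum u_e$. Let $(\theta_e)$ be a uniformly random flow on $\Gamma$,
with values in $\mathbb R/2\pi\Z$ for $\Z^n$ and in $\{0,\pi\}$ for
$\Q_n$. Put
\[
 \psi(u)=\Ex\exp\Big(-\sum_eu_e(1-\cos\theta_e)\Big),\qquad
 K_n(u)=\sum\prod_e\big(D^{*d_e}*e^{-nu_e(\delta_0-D)}\big)(x_e).
\]
The second sum is over the positions in $\G$ of the vertices of $\Gamma$,
with $o$ at $0$. Here $x_e$ is the displacement along $e$, and the
exponential is taken with respect to convolution. This exponential is a
product over the $n$ coordinates, so Fourier transformation gives
\begin{equation}\label{e:kappa}
 K_n(u)=\prod_e(1+n^{-1}\partial_{u_e})^{d_e}\psi(u)^n
 =\psi(u)^n\sum_{j=0}^d\kappa_j(u)n^{-j}.
\end{equation}
The $\kappa_j$ do not depend on $n$, and are holomorphic where
$\psi\ne0$.

Expanding $e^{nU}K_n(u)$ in powers of $u$ and integrating term by term
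gives
\[
 A_q=n^\ell\int_{[0,\infty)^\ell}U^qK_n(u)\,du .
\]
More precisely, $A_q$ is the asymptotic series, as $n\to\infty$, of this
integral restricted to a small neighbourhood of $0$. This is seen by
replacing $u$ by $u/n$, since $\log\psi(u)=-U+O(U^2)$.

Write $u=\lambda v$, with $v$ in the unit simplex, which has volume
$1/(\ell-1)!$. Let $\psi_v(\lambda)=\psi(\lambda v)$, and let
$\lambda_v(t)$ be the inverse function of $-\log\psi_v$ near $0$. By
Watson's lemma,
\begin{equation}\label{e:Fq}
 F_q:=\B A_q=\sum_{j=0}^dV_{j,q}^{(\ell-j)},\qquad
 V_{j,q}(t)=\int dv\int_0^{\lambda_v(t)}
 \kappa_j(\lambda v)\lambda^{\ell+q-1}\,d\lambda .
\end{equation}
A derivative of negative order means a repeated integral from $0$. If
$\ell=0$, we take $V_{j,0}=\kappa_j(0)$ and $V_{j,q}=0$ for $q\ge1$.

Given $v$, let $S$ be a series class for which $v_S=\sum_{e\in S}v_e$ is
largest, and put
\[
 \rho=(1-v_S)/v_S,\qquad\mu=v_S\lambda,\qquad\xi=\rho\mu=\lambda-\mu .
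\]
When $\rho=0$ we have $\psi_v=\psi_0$, and we write $\mu_0(t)$ for
$\lambda_v(t)$. For the main skeleton,
$A_0=\sum_{b\ge6}(b-5)D^{*b}(0)$. Formally,
$\sum_bD^{*b}(0)=n\int\psi_0^n\,d\mu$ and
$\sum_b(b+1)D^{*b}(0)=n^2\int\mu\psi_0^n\,d\mu$. So its transform $F_0$ is
\begin{equation}\label{e:main}
 F_{\rm main}=(\mu_0^2/2)''-6\mu_0'+\text{a polynomial}.
\end{equation}

Let $\Pa$ be the path that runs along the real axis from $0$ to
$\re t_*$, and then vertically to $t_*$. Its final direction is $\omega=i$
for $\Z^n$ and $\omega=1$ for $\Q_n$. For small $R>0$, put
$t_1=t_*-R\omega$. Let $\Pa_1$ be the part of $\Pa$ up to $t_1$, and $\Nb$
its open $R/2$-neighbourhood.

\begin{lemma}\label{l:inverse}
There is $\rho_0\in(0,1)$ such that the following hold for every
sufficiently small $R$. The constants may depend on $R$, but not on the
skeleton or on $v$.

{\rm(i)} Each $\lambda_v$ extends holomorphically to the
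$3R/4$-neighbourhood of $\Pa_1$, with $|\lambda_v|\le C$.

{\rm(ii)} If $\rho>\rho_0$, the same holds on the disc $|t-t_1|<2R$.

{\rm(iii)} Let $\rho\le\rho_0$ and $0<\vartheta\le\frac18$. There is a
Jordan curve in the $\mu$-plane, of length at most $C\log(1/\vartheta)$,
on and inside which $T(\mu)=-\log\psi_v(\mu/v_S)$ is holomorphic. Inside
the curve, $T-t_1$ has a single simple zero, at $v_S\lambda_v(t_1)$. On
the curve,
\begin{gather*}
 \re\mu\ge0,\qquad1\le|\mu|\le C\log(1/\vartheta),\qquad|\xi|\le1,\qquad
 |\psi_0(\mu)|\ge\tfrac15,\\
 |\psi_v|\ge e^{-2|\xi|}|\psi_0(\mu)|,\qquad
 |T-t_1|\ge R(1-\vartheta)+|\xi|/2 .
\end{gather*}

{\rm(iv)} $F_{\rm main}$ extends along $[t_1,t_*)$, and there
$|F_{\rm main}(t)|\ge c|t-t_*|^{-3/2}$ for $t$ near $t_*$.
\end{lemma}

\subsection{Estimates for one skeleton}

\begin{lemma}\label{l:skeleton}
Fix $R$ as in Lemma~\ref{l:inverse}. Each $F_q$ extends holomorphically
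to $\Nb$, with
\begin{equation}\label{e:sup}
 |F_q|\le C^{E+q}E^{-L}.
\end{equation}
There is $\delta>0$ such that, if $E\le\delta M$ and
$\Lambda=C\log(M/E)$, then
\begin{equation}\label{e:deriv}
 |F_q^{(M)}(t_1)|\le M!R^{-M}\,\Lambda^{E+q}E^{-L}\,M(E/M)^{r_*}.
\end{equation}
\end{lemma}

\begin{proof}
In $K_n(\lambda v)$, bound the lines of a spanning tree in $\ell^1$ and
the other $L$ lines in $\ell^\infty$. Since $\|D\|_\infty\le1/n$, this
gives $|K_n(\lambda v)|\le n^{-L}e^{2n|\lambda|}$ for every integer
$n\ge1$. At $\lambda=\lambda_v(t)$ we have $\psi=e^{-t}$. Apply
Lemma~\ref{l:interp}, with $N=4E$, to the polynomial
$n^dK_n/\psi^n$. In the regions of Lemma~\ref{l:inverse}(i) and (ii), we
find that
\begin{equation}\label{e:kappabd}
 |\kappa_j(\lambda_v(t)v)|\le C^EE^{j-L}.
\end{equation}
So $|V_{j,q}|\le C^{E+q}E^{j-L}/\ell!$ on a fixed neighbourhood of
$\overline\Nb$. Taking $\ell-j\ge0$ derivatives costs a factor
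$C^E(\ell-j)!$, and taking $j-\ell>0$ integrals gives a factor
$C^E/(j-\ell)!$. In either case \eqref{e:sup} follows.

For \eqref{e:deriv}, we may assume $\ell\ge1$, since otherwise $F_q$ is a
polynomial of degree less than $M$. Write $M_j=M+\ell-j$. For small
$\delta$ we have $M/2\le M_j\le2M$ and $M_j!\le C^EM!M^{\ell-j}$. We split
the $v$-integral in $V_{j,q}^{(M_j)}(t_1)$ into two parts.

\smallskip\noindent\emph{The part with $\rho>\rho_0$.}
By \eqref{e:kappabd} and Cauchy's estimate on the circle of radius $3R/2$,
this part contributes at most
\[
 M!R^{-M}(2/3)^MC^{E+q}E^{-L}M^\ell/\ell!\,.
\]
Since $M^\ell/\ell!\le5^\ell e^{M/5}$, this is at most
$M!R^{-M}C^{E+q}E^{-L}e^{-M/5}$. For small $\delta$ we have
$e^{-M/5}\le M(E/M)^{r_*}$, as required.

\smallskip\noindent\emph{The part with $\rho\le\rho_0$.}
There are at most $E$ choices of $S$; fix one. Write $u=\mu\tilde v$ with
$\tilde v=v/v_S$, and use the curve of Lemma~\ref{l:inverse}(iii) with
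$\vartheta=E/M$. By the residue theorem, the contribution to
$V_{j,q}^{(M_j)}(t_1)$ is
\begin{equation}\label{e:residue}
 \frac{(M_j-1)!}{2\pi i}\int d\tilde v\oint
 \frac{\kappa_j(\mu\tilde v)\,\lambda^q\mu^{\ell-1}}
 {(T(\mu)-t_1)^{M_j}}\,d\mu .
\end{equation}
On the curve, $|T-t_1|^{-M_j}\le C^ER^{-M}e^{-M|\xi|/8}$.

We next show that, on the curve and for every integer $n\ge1$,
\begin{equation}\label{e:Knear}
 |K_n(\mu\tilde v)|\le C^E|\psi_0(\mu)|^ne^{6n|\xi|}n^{-g}.
\end{equation}
Summing over the positions of the beads convolves the lines of $S$. The
result is a power of $D$ convolved with $e^{-n\mu(\delta_0-D)}$, evaluated
at the sum $x$ of the displacements across the beads. Each
one-dimensional factor of $e^{-n\mu(\delta_0-D)}$ equals $\psi_0(\mu)$ at
$0$, and has modulus at most $1\le5|\psi_0(\mu)|$ elsewhere. So the result
is bounded by $5^d|\psi_0(\mu)|^n5^{\|x\|_1}$.

We absorb $5^{\|x\|_1}$ by giving each line in a bead an extra factor
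$5^{\|x_e\|_1}$. The kernel of such a line is then bounded by
$5^{d_e}D^{*d_e}*h_e$, where $h_e\ge0$ and $\|h_e\|_1\le e^{6n|u_e|}$.
Here $\sum_{e\notin S}|u_e|=|\xi|$. Using a spanning tree as before, the
$i$th bead gives a factor $n^{-L_i}$. A free bead with $L_i=1$ is a cycle
with $\sum d_e\ge3$, by Section~\ref{s:skel}, so it gives
$\|D^{*3}\|_\infty\le6n^{-2}$ instead. This proves \eqref{e:Knear}.

Note that $d\ge g$, and apply Lemma~\ref{l:interp} to $n^dK_n/\psi^n$ with
$N=\lfloor M/128\rfloor$. This yields
\[
 \sum_j|\kappa_j|M^{-j}\le C^Ee^{8N|\xi|}N^{-g}
 \le C^Ee^{M|\xi|/16}M^{-g}.
\]
We are left with a factor $e^{-M|\xi|/16}\le e^{-M\rho/16}$. The $k'$ long
lines of $S$ have total $\tilde v$-mass $1$, and the other $\ell-k'$ have
total mass $\rho$. Therefore
\[
 \int e^{-M\rho/16}\,d\tilde v\le(16/M)^{\ell-k'}/(k'-1)!\,.
\]
The sum of \eqref{e:residue} over $j$ is thus at most
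$M!R^{-M}\Lambda^{E+q}M^{k'-1-g}/(k'-1)!$. Finally,
\[
 \frac{M^{k'-1-g}}{(k'-1)!}\le C^EM^{1-r}E^{-k'}
 =C^EM(E/M)^rE^{-g-2},
\]
and \eqref{e:r} gives \eqref{e:deriv}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:sing}}

Assume that $\B z$ extends to a neighbourhood of $\Rec$. Substitute
$p=z(s)/\Omega$, and put $y=(1+\Omega p^2)^{-1}$ and $\tilde z=zy$. Since
$a_1=a_2=1$, we have $\tilde z=1+O(s^2)$. This is the reason for removing
the spikes. Write $\tilde z=(1+s\varepsilon)^{-1}$, so that $\varepsilon$
is a series without constant term.

A diagram contributes $wy^{-E}\tilde z^{\,b}\Omega^{-b}\hom(\Gamma)$ to
\eqref{e:Sigmam}. We have $b=d-\ell+J$, and we expand $\tilde z^J$ by the
binomial series. By \eqref{e:Aq}, the Borel transform $B_m$ of $\Sigma_m$
is
\begin{equation}\label{e:Bm}
 B_m=\sum_{\substack{\text{skeletons of}\\\text{complexity }m}}w
 \sum_{q\ge0}\frac{(-1)^q}{q!}\,\Theta_q\star F_q,\qquad
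 \Theta_q=\B(y^{-E}\tilde z^{\,d-\ell}\varepsilon^q).
\end{equation}
By \eqref{e:power}, $|\Theta_q|\le C^{E+q}/q!$ on a fixed convex
neighbourhood $W$ of $\Rec$. Also $\Theta_0(0)=1$, and $\Theta_q(0)=0$ for
$q\ge1$. Fix $R$ so small that Lemma~\ref{l:inverse} applies and $W$
contains the $9R$-neighbourhood of $\Rec$.

\smallskip\noindent\emph{Convergence on $\Nb$.}
For $t\in\Nb$, take the integral in \eqref{e:star} along $\Pa_1$ followed
by a short segment. Then $t-t'$ stays within $R$ of $\Rec$. By
\eqref{e:count}, \eqref{e:sup} and $E\le4m$, the function $B_m$ extends to
$\Nb$, with $|B_m|\le C^m$.

Near $0$ there is a much better bound. We have
$|\B(s^{b-j}z^b)|\le C^b|t|^{b-j}/(b-j)!$, so Lemma~\ref{l:complex} gives,
on a small fixed disc,
\[
 |B_m(t)|\le\sum_{b\ge m/2}C^b|t|^{b/2}b^{-m/6}\le C^mm^{-m/6}.
\]
The two-constants theorem \cite{Ran} bounds $|B_m|$, on any compact subset
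of $\Nb$, by a weighted geometric mean of these two bounds, with positive
weights independent of $m$. Thus
\begin{equation}\label{e:super}
 |B_m|\le C^mm^{-cm}\quad\text{on each compact subset of }\Nb .
\end{equation}
So $B=\sum_mB_m$ converges on $\Nb$, and continues the Borel transform of
$\hat\Pi(z(s),s)$.

\smallskip\noindent\emph{Derivatives at $t_1$.}
Let $M$ be large. By \eqref{e:super} and Cauchy's estimate, the terms with
$m>\delta M/8$ contribute $o(M!R^{-M})$ to $B^{(M)}(t_1)$. In the
remaining terms $E\le\delta M/2$, and we use
\[
 (\Theta_q\star F_q)^{(M)}(t_1)
 =\sum_{i=0}^M\Theta_q^{(i)}(0)F_q^{(M-i)}(t_1)
 +\int_{\Pa_1}\Theta_q^{(M+1)}(t_1-t)F_q(t)\,dt .
\]
On $\Rec$ we have $|\Theta_q^{(i)}|\le i!(8R)^{-i}C^{E+q}/q!$. By
\eqref{e:sup} and Cauchy's estimate, the integral and the terms with
$i>M/2$ total at most $M!R^{-M}2^{-M}C^{E+q}E^{-L}/q!$. After summing over
$q$ and over skeletons, this is negligible if $\delta$ is small.

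For $i\le M/2$, we use \eqref{e:deriv} with $M-i$ in place of $M$. The
$i$th term is at most
\begin{equation}\label{e:term}
 M!R^{-M}\,8^{-i}\binom Mi^{-1}\frac{\Lambda^{E+q}}{q!}\,
 E^{-L}M(E/M)^{r_*},
\end{equation}
after increasing the constant in $\Lambda$. The sum over $q$ in
\eqref{e:Bm} produces the factor
$\sum_q\Lambda^q/q!^2\le e^{2\sqrt\Lambda}=M^{o(1)}$. By \eqref{e:count},
the sum over all skeletons except the main one produces the factor
\[
 \sum_{E\le\delta M/2}\big(C\log(M/E)\big)^EM(E/M)^{1\vee(E/8)}
 \le C(\log M)^{16},
\]
provided $\delta$ is small. Indeed, for $E>16$ the summand is at most
$E2^{-E}$. For the main skeleton, the terms with $i\ge1$ in \eqref{e:term}
contain $\binom Mi^{-1}\le1/M$. The term with $i=0$ vanishes unless $q=0$.
Altogether,
\[
 B^{(M)}(t_1)=-\tfrac12F_{\rm main}^{(M)}(t_1)+O(M!R^{-M}M^{1/4}).
\]
Summing the Taylor series at $t_1$, we find that
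$B+\frac12F_{\rm main}=O(|t-t_*|^{-5/4})$ on $[t_1,t_*)$. By
Lemma~\ref{l:inverse}(iv), $B$ is unbounded as $t\to t_*$ along $\Pa$. So
it has no holomorphic extension to a neighbourhood of $\Rec$. \qed

\section{Proof of the remaining estimates}\label{s:error}

\subsection{Preliminaries}

Write $\psi_v(\lambda)=e^{-\lambda}\Ex e^{\lambda X}$, with
$X=\sum v_e\cos\theta_e$. Each $\theta_e$ is uniform, because $\Gamma$ has
no bridge. Lines in series have the same cosine. Two lines not in series
have independent angles, because some spanning tree avoids both. We draw
two conclusions, in which $\theta,\theta'$ are independent and uniform.

Suppose that $v_S\le\bar v$, where $\bar v\ge\frac12$. The vector of class
masses is then a convex combination of permutations of
$(\bar v,1-\bar v,0,\dots,0)$. By Jensen's inequality,
\begin{equation}\label{e:cx}
 \Ex f(X)\le\Ex f\big(\bar v\cos\theta+(1-\bar v)\cos\theta'\big)
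 \qquad\text{for convex $f$.}
\end{equation}

Next, write $\lambda X=\mu\cos\theta_S+\xi X'$. Given $\theta_S$, the
variable $X'$ is a convex combination of variables distributed as
$\cos\theta$. With $a=\re\xi\ge0$, Taylor's formula gives
$|e^{\xi x}-1-\xi x|\le|\xi|^2a^{-2}(e^{ax}-1-ax)$ for real $x$, and the
right side is convex in $x$. Hence, for $\re\mu\ge0$,
\begin{equation}\label{e:pert}
 \psi_v(\lambda)=e^{-\xi}\big(\psi_0(\mu)+\mathcal E\big),\qquad
 |\mathcal E|\le\psi_0(\re\mu)\,|\xi|^2\,
 \frac{\Ex e^{a\cos\theta}-1}{a^2}.
\end{equation}

\begin{lemma}\label{l:path}
For each $\epsilon>0$ there are $c,C$ with the following property. Every
$\lambda_v$ continues along $\Pa$ to each point $t$ with
$\rho+|t-t_*|\ge\epsilon$, and is holomorphic and bounded by $C$ within
distance $c$ of $t$. For $\Z^n$, $\mu_0(t)\to\mu_*$ as $t\to t_*$ along
$\Pa$.
\end{lemma}

For real $\lambda\ge0$ we have $-\psi_v'(\lambda)\ge e^{-2\lambda}$, and
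\eqref{e:cx} gives
$\psi_v(\lambda)\le\psi_0(\bar v\lambda)\psi_0((1-\bar v)\lambda)$. At
infinity, $\psi_0$ tends to $0$ for $\Z^n$ and to $\frac12$ for $\Q_n$. So
on the real part of $\Pa$, the real root of $\psi_v=e^{-t}$ is uniformly
bounded in the stated range, and the inverse function theorem applies
uniformly. This proves the lemma for $\Q_n$. For $\Z^n$ it remains to
treat the vertical segment.

\subsection{Proof of Lemma~\ref{l:path} for $\Z^n$}\label{s:bessel}

The numerical values below can be checked from the first nine terms of the
power series of $I_0$ and $I_1$. At $1.28+2.98i$, to five places,
\[
 I_0=-0.59361+0.51128i,\qquad I_1=-0.59373+0.51122i .
\]
At this point $f=I_0-I_1$ satisfies $|f|<1.5\cdot10^{-4}$ and $|f'|>0.24$,
while $|f''|<3$ nearby. By Rouch\'e's theorem, $f$ has a unique zero
$\mu_*$ within $10^{-3}$ of it. (These zeros are tabulated in \cite{Mac}.)
Writing $t_*=\alpha+i\beta$, we get $0.217<e^{-\alpha}<0.218$, and
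$\beta=0.5494$ to four places. Also $\psi_0'(\mu_*)=0$, and Bessel's
equation reads
\begin{equation}\label{e:ode}
 \mu\psi_0''+(2\mu+1)\psi_0'+\psi_0=0 .
\end{equation}

Call a complex number $Z$ \emph{small} if $|Z|<e^{-\alpha}$, \emph{large}
if $|Z|>e^{-\alpha}$, and \emph{low} if $\im(e^{i\beta}Z)<0$. No such
number lies on the arc
$\mathcal A=\{e^{-\alpha-i\beta'}:|\beta'|\le\beta\}$. We will give a
polygon, symmetric about the real axis, whose upper half runs from a
positive real point to $0$. Along this half, $\psi_v$ is first small, then
low, then large. On the last part, the continuous argument of $\psi_v$
that vanishes at $0$ stays in $(-2\pi-\beta,\pi-\beta)$. There is one
exception: if $\rho=0$, then $\psi_v=e^{-t_*}$ at the vertex $\mu_*$.

The union of the small and low sets is simply connected. So the image of
the upper half is homotopic, off $\mathcal A$, to a segment ending at $-i$
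followed by the quarter circle from $-i$ to $1$. The image of the polygon
therefore winds once around $\mathcal A$. It follows that $\psi_v=e^{-t}$
has a unique simple root inside the polygon for each $t$ on the vertical
segment, apart from $t=t_*$ when $\rho=0$. At $t=\alpha$ this is the real
root. The margins in the inequalities below depend only on $\rho$ and the
position on the polygon, which gives the uniformity in
Lemma~\ref{l:path}.

\smallskip\noindent{\bf The case $\rho\ge\frac14$.}
We use the rectangle $[0,2.3]\times[-1.75,1.75]$ in the $\lambda$-plane.
Apply \eqref{e:cx} with $\bar v=\frac45$, and let $X_0$ be the variable on
its right side. Then $X_0$ is symmetric, and $\Ex X^2\le\Ex X_0^2=0.34$.

On the right edge, $|\psi_v|\le\psi_0(1.84)\psi_0(0.46)<0.216$, so
$\psi_v$ is small. On the left edge,
$\re\Ex e^{\lambda X}\ge1-0.17\cdot1.75^2>0.47$. So $\psi_v$ is large
there, with argument in the required range.

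On the top edge $\lambda=x+1.75i$, we need
$\Ex[e^{xX}\sin(\beta-1.75+1.75X)]<0$. On $[-1,1]$ the sine changes sign
once, from negative to positive, say at $X_1$. The expectation multiplied
by $e^{-xX_1}$ is therefore increasing in $x$, and it suffices to take
$x=2.3$. Call the resulting integrand $f(X)$. Then
\[
 f''(X)=8.3525\,e^{2.3X}\sin(\varphi+1.75X),\qquad 0.1<\varphi<0.101 .
\]
This is positive on $[0,1]$. On $[-1,0]$ it is at least
$-8.3525\max_ue^{-2.3u}(1.75u-0.1)>-2.1$. So $f(X)+1.05(X\wedge0)^2$ is
convex, and $\Ex f(X)\le\Ex f(X_0)+0.1785$. Finally,
\[
 I_0(1.84+1.4i)\,I_0(0.46+0.35i)=0.8282+1.5730i
\]
to four places. Multiplying by $e^{i(\beta-1.75)}$ and taking the
imaginary part gives $\Ex f(X_0)<-0.20$. So $\psi_v$ is low on the top
edge.

\smallskip\noindent{\bf The case $\rho\le\frac14$.}
We work in the $\mu$-plane, with vertices $4$, $4+i\im\mu_*$, $\mu_*$ and
$0$. On the right edge, $|\psi_v|\le\psi_0(4)<0.208$.

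On the top edge, let $Q=-\mu\psi_0'/\psi_0$. By \eqref{e:ode},
$Q'=1-2Q+Q^2/\mu$ and $Q(\mu_*)=0$. Thus
\[
 Q(\mu_*+h)=\int_0^he^{-2(h-h')}\,(1+Q^2/\mu)\big|_{\mu=\mu_*+h'}\,dh'
 \qquad(h\ge0).
\]
As long as $|Q|\le1$, we have $|Q^2/\mu|<\frac13$, and hence
$|Q|<\frac23$. So these bounds hold throughout, and $|\arg Q|<20^\circ$.
As $0<\arg\mu<67^\circ$, we get $\re(Q/\mu)>0$. Therefore
$|\psi_0(\mu)|<e^{-\alpha}$ for $h>0$. Now use
$I_0(a)-1\le\frac a4(e^a-1)$ in \eqref{e:pert}. On this edge
$\psi_0(\re\mu)<0.405$ and $|\mu|^2/\re\mu<8.23$, so
$|\mathcal E|\le0.21(e^a-1)$. Hence $\psi_v$ is small, except when
$\rho=h=0$.

On the slanted edge we have $a<0.33$, so
$|\mathcal E|\le0.252\,\psi_0(\re\mu)|\xi|^2$. First let $\mu=(1-h)\mu_*$
with $0\le h\le0.45$, and write
$\Phi=\psi_0(\mu)/\psi_0(\mu_*)=1+\sum_{k\ge2}c_kh^k$. From \eqref{e:ode},
\[
 c_2=-\frac{\mu_*}2,\qquad c_3=-\frac{\mu_*(1+\mu_*)}3,\qquad
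 c_4=-\frac{\mu_*(6+5\mu_*+4\mu_*^2)}{24}.
\]
To within $0.02$ these are $-0.64-1.49i$, $1.99-3.54i$ and $6.52-0.36i$.
Let $Y=1-\cos\theta$. Since $Y^3e^{-1.279Y}$ increases on $[0,2]$ and
$\Ex(Y/2)^2=\frac38$, for $k\ge5$ we have
\[
 |c_k|\le\frac{e^\alpha|\mu_*|^k}{k!}\,\Ex[Y^ke^{-1.279Y}]
 \le\frac38\,e^{\alpha-2.558}\,\frac{6.49^k}{k!}<14 .
\]
These terms total at most $25.5h^5$ in modulus. It follows that
$\im\Phi\le-0.7h^2$ and $\re\Phi\ge0.8$. Put $b=\im\xi\in[0,0.75]$. Then
$|\xi|^2\le1.19b^2$ and $\psi_0(\re\mu)<0.56$, so
$e^\alpha|\mathcal E|\le0.6b$. Consequently
\[
 e^{\alpha+a}\im(e^{i\beta}\psi_v)\le-0.7h^2\cos b-0.8\sin b+0.6b .
\]
So $\psi_v$ is low, except when $\rho=h=0$.

Finally, let $\mu=x\mu_*$ with $0\le x\le0.55$. The power series gives
\[
 \re\big(e^{-i\pi/4}I_0(\mu)\big)
 \ge(0.998-1.82x^4+0.7x^6)/\sqrt2>0.6 .
\]
Also $e^\lambda\psi_v=I_0(\mu)+e^\mu\mathcal E$, with
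$|e^\mu\mathcal E|<0.06$. Since $\re\lambda<0.881$, we get
$|\psi_v|>0.54e^{-0.881}>0.22$. So $\psi_v$ is large. Its argument lies in
$(-\frac\pi4-2.1,\frac{3\pi}4)$, which is in the required range.

\smallskip
It remains to find the limit of $\mu_0$. By \eqref{e:ode},
\begin{equation}\label{e:sqrt}
 -\log\psi_0(\mu)=t_*+\frac{(\mu-\mu_*)^2}{2\mu_*}+O(|\mu-\mu_*|^3).
\end{equation}
For $t$ just below $t_*$, one root has $\arg(\mu-\mu_*)$ close to
$-11.6^\circ$. It lies inside the polygon, so it is $\mu_0(t)$. \qed

\subsection{Proof of Lemma~\ref{l:inverse}}

For $\Q_n$, $\mu_0(t)=-\frac12\log(2e^{-t}-1)$. For $\Z^n$, by
\eqref{e:sqrt}, $\mu_0$ is locally a holomorphic function of
$\sqrt{t-t_*}$, with nonzero derivative and value $\mu_*\neq 0$ at the
origin. In both cases (iv) follows from \eqref{e:main}.

These descriptions also give a small $R_0$ with the following properties.
Put $t_0=t_*-R_0\omega$. On the disc $|t-t_0|<R_0$, the function $\mu_0$
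is univalent, and
\[
 \re\mu_0\ge0,\qquad|\mu_0|\ge1,\qquad|\arg(\mu_0/\omega)|\le\pi/6,
 \qquad|e^{-t}|\ge\tfrac15 .
\]
On the circle $|t-t_0|=R_0-\vartheta'$, with $\vartheta'$ small, both
$|\mu_0|$ and the length of the image are at most $C\log(1/\vartheta')$.
Here $C$ does not depend on $R$.

For (iii), take the image of this circle with
$\vartheta'=R\vartheta+\rho^2$. On and inside it,
$|\xi|\le C\rho\log(1/\rho)$. By \eqref{e:pert},
\[
 T(\mu_0(t'))=t'+\eta,\qquad\eta=\xi+O(|\xi|^2).
\]
We can therefore fix $\rho_0$, independently of $R\le R_0/2$, so that
$|\arg(\eta/\omega)|\le\pi/4$ and $|\eta|\le(R_0/8)\wedge2|\xi|$. These
bounds give $|(R_0-R)\omega-\eta|\le R_0-R-0.58|\eta|$. We may also assume
that $0.58|\eta|\ge|\xi|/2+\rho^2$. By convexity, for every $t$ in the
segment $[t_0,t_1]$ and every $t'$ on the circle,
\begin{equation}\label{e:rouche}
 |t_0-t+\eta|\le|t'-t_0|-\big(R(1-\vartheta)+|\xi|/2\big).
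\end{equation}
Since $T-t=(t'-t_0)+(t_0-t+\eta)$, this proves the lower bound on
$|T-t_1|$. By Rouch\'e's theorem, it also shows that $T=t$ has exactly one
root inside the curve whenever $t$ is within $R(1-\vartheta)$ of the
segment.

We check that this root is $v_S\lambda_v(t)$. For $\Q_n$ it is real when
$t$ is real, and the real root is unique. For $\Z^n$ and small $\rho_0$,
the root at $t=t_0$ is close to $\mu_0(t_0)$. So it lies inside the
polygon of Section~\ref{s:bessel}, where the root is unique. Analytic
continuation gives the claim for the other $t$. This proves (iii).

Taking $\vartheta=\frac18$, we also obtain (i) near $[t_0,t_1]$ when
$\rho\le\rho_0$. The rest of (i), and (ii), follow from Lemma~\ref{l:path}
with $\epsilon=\rho_0\wedge R_0$, once $R$ is small enough. \qed

\subsection{Proof of Proposition~\ref{p:trunc}}\label{s:trunc}

We first recall the facts that we need from \cite{HS90,BCHSS2}; see also
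\cite[Section~3]{HS05}. We have
$\hat\Pi_p=\sum_{N\ge0}(-1)^N\hat\Pi^{(N)}_p$. Here $\hat\Pi^{(N)}_p$ is
the sum of $p^N\mathbb P(E^{(N)})$ over directed bonds
$(u_j,v_j)_{0\le j<N}$ and a vertex $u_N$, with $v_{-1}=0$, and with
$u_0\ne0$ if $N=0$. The event $E^{(N)}$ concerns independent
configurations, called levels $0,\dots,N$. Let $\tilde C_j$ be the
level-$j$ cluster of $v_{j-1}$ when $\{u_j,v_j\}$ is made vacant. At level
$0$, the event requires two bond-disjoint paths from $0$ to $u_0$. At
level $j\ge1$, it requires that $v_{j-1}$ be connected to $u_j$, that
every such connection meet $\tilde C_{j-1}$, and that there be no pivotal
bond $(u',v')$ for it such that every path from $v_{j-1}$ to $u'$ meets
$\tilde C_{j-1}$.

On $E^{(N)}$ there is a \emph{witness}, a system of occupied paths,
possibly of length zero, which are bond-disjoint within each level. We
list it as a sequence of chains. The first is $(0,u_0,w_0,0)$, at level
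$0$. For each $1\le j\le N$ there are two more chains, either
\[
 (u_{j-1},v_{j-1},t_j,z_j,w_{j-1})\text{ and }(t_j,w_j,u_j,z_j),
\]
or
\[
 (u_{j-1},v_{j-1},w_j,t_j,z_j,w_{j-1})\text{ and }(t_j,u_j,z_j).
\]
Here $(u_{j-1},v_{j-1})$ is the given bond, $z_j$ is joined to $w_{j-1}$
at level $j-1$, and the other paths are at level $j$. We take $w_N=u_N$,
and the first alternative when $j=N$. Each chain after the first has both
ends on earlier chains.

Let $\tau_p(x)$ be the probability that $0$ is connected to $x$. The
infrared bound $0\le\hat\tau_p\le C/(1-\hat D)$ holds, and the eighth
power of its right side has bounded integral
\cite[proof of Lemma~3.1]{HS06}. On $\Q_n$ this statement excludes the
zero mode, which contributes $2^{-n}\chi^8\le1$ to $\int\hat\tau_p^8$.
Pairing steps gives $D^{*2k}(0)\le(2k/n)^k$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{e:chainbd}
 \|(\Omega pD)^{*k}*\tau_p^{*4}\|_\infty\le C(\Omega p)^k(2k/n)^{k/2}.
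\end{equation}
By the BK inequality, a path of length at least $k$ from $0$ to $x$ has
probability at most $((\Omega pD)^{*k}*\tau_p)(x)$.

Now assign a minimum length to each path of a witness. Let $K'\ge1$ be the
sum of these lengths plus $N$. Apply the BK inequality, and sum over the
interior vertices of the chains in reverse order, using \eqref{e:chainbd}
for each chain. The total weight of such witnesses is at most
\begin{equation}\label{e:witness}
 C^N(C\Omega p)^{K'}(k_{\max}/n)^{K'/2},
\end{equation}
where $k_{\max}\le K'$ is the largest total assigned to one chain,
counting the given bonds. Write $\Delta=(C\Omega p)^K(K/n)^{K/2}$. Taking
all minimum lengths zero shows that
$\sum_{N\ge K}\hat\Pi_p^{(N)}\le\Delta$. So let $N<K$.

\smallskip\noindent\emph{Admissible sets.}
Fix the $u_j,v_j$. Call a finite set $H$ of bonds in the $N+1$ levels
\emph{admissible} if it satisfies two conditions. First, for each $j$, its
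level-$j$ bonds together with $v_{j-1}$ and $u_j$ form a connected graph
$H_j$. Second, the multigraph obtained by superimposing the $H_j$ and the
bonds $(u_j,v_j)$ has no bridge. The \emph{size} of $H$ is $|H|+N$.
Witnesses are admissible, and so are unions of admissible sets.

An admissible set of size $b$ uses at most $b/2$ coordinate directions.
Given these, it can be encoded by a labelled plane tree with $b$ steps,
which also records $N$ and the $u_j,v_j$. So the sum of $p^b$ over all
these data is at most
\begin{equation}\label{e:adm}
 \binom n{\lfloor b/2\rfloor}(Cb)^bp^b\le(C\Omega p)^b(b/n)^{b/2}
 \qquad(b\le n).
\end{equation}

Let $f(\mathcal O)$ be the indicator of $E^{(N)}$, as a function of the
set $\mathcal O$ of occupied bonds. Clusters are finite, so
\[
 f(\mathcal O)=\sum_{H\subset\mathcal O}\hat f(H),\qquad
 \hat f(H)=\sum_{H'\subset H}(-1)^{|H\setminus H'|}f(H').
\]
We claim that $\hat f(H)=0$ unless $H$ is admissible. It suffices to show
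that, on the subsets of an inadmissible $H$, either $f$ vanishes or $f$
does not depend on some bond. This is clear if some $H_j$ is disconnected.
If a bridge separates $0$ from $u_N$, there is no witness. Any other
bridge cuts off a part which contains no $u_j$ or $v_j$, and meets only
one level. Then $f$ does not depend on that bridge. This proves the claim.

\smallskip\noindent\emph{Truncation.}
Replace $f$ by the sum over admissible $H\subset\mathcal O$ of size less
than $K$. After taking expectations and summing, this gives a polynomial
in $p$ of degree less than $K$. An error arises only if $\mathcal O$
contains an admissible set of size at least $K$. We distinguish two cases.

Suppose that $\mathcal O$ contains no admissible set of size less than
$K$. The error is then $f(\mathcal O)$, and any witness has size at least
$K$. There are at most $C^K$ ways to assign minimum lengths with $K'=K$.
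By \eqref{e:witness}, this case contributes at most $\Delta$.

Otherwise, the error is at most $C^K$ times the number of sets $H$ which
are maximal among the admissible subsets of $\mathcal O$ of size less than
$K$. Each such $H$ lies in a strictly larger admissible set
$H'\subset\mathcal O$. Choose a bond of $H'_j\setminus H_j$ with an end in
$H_j$. If its other end is not in $H_j$, consider the component of that
end in $H'_j$ with the vertices of $H_j$ removed. The chosen bond is not a
bridge. So either this component has a second bond to $H_j$, or it shares
a site with some other level $H'_{j'}$, within which that site is joined
to $H_{j'}$.

In every case we obtain two paths of new occupied bonds, disjoint as sets
of bonds in the levels, from vertices of $H$ to a common site. Adding them
to $H$ gives a larger admissible set. If their total length is less than
$K$, maximality shows that the new set has size in $[K,2K)$. It has at
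most $4^K$ subsets, so \eqref{e:adm} bounds this contribution by $\Delta$.
If their total length is at least $K$, use independence from $H$ and the
BK inequality. The contribution is then at most
\[
 C^K\sum_{b<K}(C\Omega p)^b(b/n)^{b/2}\cdot K^2(K+1)\,
 \|(\Omega pD)^{*K}*\tau_p^{*2}\|_\infty\le\Delta ,
\]
by \eqref{e:chainbd}, after increasing the constant in $\Delta$.

Thus $\hat\Pi_p$ is within $\Delta$ of a polynomial in $p$ of degree less
than $K$. Since $\Delta=O(p^K)$ as $p\to0$, this is the Taylor polynomial
$\sum_{b<K}\sigma_b(n)p^b$. \qed

\begin{thebibliography}{99}

\bibitem{BCHSS2} C.~Borgs, J.T.~Chayes, R.~van der Hofstad, G.~Slade and
J.~Spencer. Random subgraphs of finite graphs: II. The lace expansion and
the triangle condition. \emph{Ann. Probab.} {\bf33} (2005), 1886--1944.

\bibitem{BCHSS3} C.~Borgs, J.T.~Chayes, R.~van der Hofstad, G.~Slade and
J.~Spencer. Random subgraphs of finite graphs: III. The phase transition
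for the $n$-cube. \emph{Combinatorica} {\bf26} (2006), 395--410.

\bibitem{GR} D.S.~Gaunt and H.~Ruskin. Bond percolation processes in $d$
dimensions. \emph{J. Phys. A} {\bf11} (1978), 1369--1380.

\bibitem{GF} P.R.~Gerber and M.E.~Fisher. Critical temperatures of
classical $n$-vector models on hypercubic lattices. \emph{Phys. Rev. B}
{\bf10} (1974), 4697--4703.

\bibitem{Gra} B.T.~Graham. Borel-type bounds for the self-avoiding walk
connective constant. \emph{J. Phys. A} {\bf43} (2010), 235001.

\bibitem{HS90} T.~Hara and G.~Slade. Mean-field critical behaviour for
percolation in high dimensions. \emph{Commun. Math. Phys.} {\bf128}
(1990), 333--391.

\bibitem{HS95} T.~Hara and G.~Slade. The self-avoiding-walk and
percolation critical points in high dimensions. \emph{Combin. Probab.
Comput.} {\bf4} (1995), 197--215.

\bibitem{HN} R.~van der Hofstad and A.~Nachmias. Hypercube percolation.
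\emph{J. Eur. Math. Soc.} {\bf19} (2017), 725--814.

\bibitem{HS05} R.~van der Hofstad and G.~Slade. Asymptotic expansions in
$n^{-1}$ for percolation critical values on the $n$-cube and $\Z^n$.
\emph{Random Structures Algorithms} {\bf27} (2005), 331--357.
arXiv:math/0401073.

\bibitem{HS06} R.~van der Hofstad and G.~Slade. Expansion in $n^{-1}$ for
percolation critical values on the $n$-cube and $\Z^n$: the first three
terms. \emph{Combin. Probab. Comput.} {\bf15} (2006), 695--713.
arXiv:math/0401072.

\bibitem{Mac} D.A.~Macdonald. The roots of $J_0(z)-iJ_1(z)=0$.
\emph{Quart. Appl. Math.} {\bf47} (1989), 375--378.

\bibitem{MM} S.~Mertens and C.~Moore. Series expansion of the percolation
threshold on hypercubic lattices. \emph{J. Phys. A} {\bf51} (2018),
475001.

\bibitem{Ran} T.~Ransford. \emph{Potential Theory in the Complex Plane}.
Cambridge University Press, 1995.

\bibitem{Wor} M.~Wortis. Linked cluster expansion. In \emph{Phase
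Transitions and Critical Phenomena}, Vol.~3 (C.~Domb and M.S.~Green,
eds.). Academic Press, 1974.

\end{thebibliography}
\end{document}
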